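\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bS}{{\mathbb S}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}

\title[Global Torelli for abelian subvarieties]{Global Torelli for abelian subvarieties of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an abelian subvariety of codimension $p$ and exponent $e$ in the Jacobian of a curve of genus at least $5pe^2$, with its induced polarization, is contained in no other Jacobian. It follows that a polarized abelian variety of degree $\chi$ and dimension at least $5\chi^3$ lies in at most one Jacobian. We also describe the fibers of the Prym map for sufficiently ramified coverings of any degree and monodromy: the Prym variety always determines the covering curve, but not always the covering map.
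\end{abstract}

\maketitle

\section{Introduction}

An abelian subvariety $A$ of the Jacobian of a curve $D$ inherits a polarization $\Xi=\Theta_D|_A$. If $(d_1,\dots,d_q)$ is the type of $\Xi$, then $e=d_q$ is its \emph{exponent} and $\chi=d_1\cdots d_q$ is its \emph{degree}. The Torelli problem for $A$ asks whether $(A,\Xi)$ determines $D$. For $A=JD$ the answer is Torelli's theorem. For the Prym variety $P(\pi)=\Ker(\Nm_\pi)^0$ of a covering $\pi:D\lra C$, the question is the main part of the Prym-Torelli problem. All our curves are smooth, complex, projective, irreducible and of positive genus.

For double coverings with $r\ge 6$ branch points the Prym map is injective. This was proved by Ikeda \cite{ik} when $C$ is elliptic and by Naranjo and Ortega \cite{no} in general. In higher degree most of the work concerns cyclic coverings. Lange and Ortega \cite{lo} studied the differential, Bor\'owka and Shatsila \cite{bs} proved generic injectivity in the \'etale case for $g(C)\ge 7$, and Shatsila \cite{sh} obtained global results over hyperelliptic curves. These theorems compare two coverings of the same prescribed kind. For an arbitrary abelian subvariety of codimension $p$, Xiao's bound on the relative irregularity \cite{xi} shows that $D$ cannot be deformed with $A$ fixed when $g(D)>6p+1$. This does not exclude that $A$ lies in a second Jacobian.

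We prove a uniqueness theorem for arbitrary abelian subvarieties, with no hypothesis at all on the second curve. Call a homomorphism $j:A\lra JX$ \emph{polarized} if $j^*\Theta_X\equiv\Xi$.

\begin{thm}\label{main}
Let $A\subset JD$ be an abelian subvariety of codimension $p$ and exponent $e$, and assume that $g(D)\ge 5pe^2$. If there is a polarized homomorphism from $A$ to the Jacobian of a curve $X$, then $X\cong D$.
\end{thm}

The case $p=0$ is Torelli's theorem. For $e=2$ the linear dependence on $p$ cannot be improved: by \cite[Theorem 1.2]{no} there are examples with $g(D)=2p+1$ which lie in infinitely many Jacobians. There is also a statement whose hypothesis involves only the abelian variety.

\begin{cor}\label{intrinsic}
A polarized abelian variety of degree $\chi$ and dimension at least $5\chi^3$ is a polarized abelian subvariety of the Jacobian of at most one curve.
\end{cor}

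For Prym varieties we determine all the coincidences, whatever the monodromy, once the ramification is large. They are governed by an intermediate curve whose genus is bounded independently of the ramification.

\begin{thm}\label{main_prym}
Let $\pi:D\lra C$ be a covering of degree $d$ with $g(D)\ge d^2(g(C)+3)$.
\begin{enumerate}
\item[a)] If there is a polarized homomorphism $P(\pi)\lra JX$, then $X\cong D$.
\item[b)] There is a factorization $D\stackrel{\rho}{\lra}Z\stackrel{f}{\lra}C$ of $\pi$, with $m=\deg\rho\ge 2$ and $g(Z)+3\le(\deg f)^2(g(C)+3)$, which has the following property. Up to isomorphism, the coverings whose polarized Prym variety is isomorphic to $P(\pi)$ are exactly the maps $f'\circ\rho$ for which there is a polarized isomorphism $P(f)\lra P(f')$ fixing every point of $P(f)[m]\subset JZ$.
\end{enumerate}
\end{thm}

If $\pi$ has no intermediate curve, then $Z=C$ and $\pi$ is the only covering of degree $d$ with its Prym variety. In general, in contrast with the case of double coverings, no amount of ramification makes the Prym map injective.

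\begin{thm}\label{main_failure}
For every even $r\ge 18$ there are two non-isomorphic coverings of elliptic curves, of degree $20$ and ramification degree $r$, which have isomorphic polarized Prym varieties and do not factor through a non-trivial isogeny.
\end{thm}

These results leave some questions open. We do not know whether the factor $e^2$ in Theorem \ref{main} is needed, nor whether examples as in Theorem \ref{main_failure} exist over curves of genus at least $2$. For double coverings our method applies when $r\ge 8$, so it does not reach the case $r=6$ of \cite{no}.

Our starting point is the idea of Naranjo and Ortega that the base locus of $|\Xi|$ is intrinsic. We do not try to describe this locus. In Section 2 we use only the multiplicities of its points and the tangent cones there, in the spirit of Andreotti and Mayer \cite{am} and of Welters \cite{we}, to compare two Jacobians which contain the same abelian variety. In Section 3 we deduce the Torelli theorem for a class of Prym varieties, and in Section 4 we find such a Prym variety inside $A$. Section 5 is devoted to the fibers of the Prym map.

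\section{Preliminaries}

\subsection{Multiplicities of the base locus}

We use the Riemann-Kempf singularity theorem \cite[Chapter VI]{acgh} in the following form. At a point $L\in\Pic^{g(X)-1}(X)$ the theta divisor has multiplicity $h^0(L)$, and the initial term of its local equation is, up to a non-zero constant,
\begin{equation}\label{kempf}
v\longmapsto\det\bigl(\cup\, v:H^0(L)\lra H^1(L)\bigr),\qquad v\in H^1(\cO_X).
\end{equation}

Let $(A,\Xi)$ be a polarized abelian variety, $\cL$ a line bundle in the class $\Xi$ and $\lambda:A\lra\widehat A$ the polarization map. For $z\in A$ put
\[
\nu(z)=\min\{\mult_z s \mid s\in H^0(A,\cL)\}.
\]
Let $j:A\lra JX$ be a polarized homomorphism. Its dual $\hat\jmath:JX\lra\widehat A$ satisfies $\hat\jmath\circ j=\lambda$. Hence $\hat\jmath$ is surjective and, with $Q=\Ker\hat\jmath$, the sum map $A\times Q\lra JX$ is \'etale and surjective. When $j$ is an embedding, $Q$ is the complementary abelian subvariety. For any line bundle $L$ on $X$ we write
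\[
h^0_Q(L)=\min_{\alpha\in Q}h^0(L\otimes\alpha).
\]

\begin{lem}\label{span}
There is $\kappa\in\Pic^{g(X)-1}(X)$ with the following properties. For $\alpha\in Q$, the pull-back $\theta_\alpha$ of the equation of the theta divisor under $z\mapsto\kappa\otimes\alpha\otimes j(z)$ is a section of $\cL$, defined up to a scalar. These sections span $H^0(A,\cL)$, and
\[
\nu(z)=h^0_Q(\kappa\otimes j(z))\qquad\text{for all } z\in A .
\]
\end{lem}

\begin{proof}
Replacing $\kappa$ by $\kappa\otimes\beta$ twists the pull-back of $\cO(\Theta_X)$ by $\hat\jmath(\beta)$. So we can choose $\kappa$ such that this pull-back is $\cL$, and the same then holds for all $\kappa\otimes\alpha$ with $\alpha\in Q$. The $\theta_\alpha$ are not all zero, since $j(A)+Q=JX$. If $k\in\Ker\lambda$, then $j(k)\in Q$, and translation by $k$ takes $\theta_\alpha$ to a multiple of $\theta_{\alpha\otimes j(k)}$. Thus the span of the $\theta_\alpha$ is stable under the theta group of $\cL$, which acts irreducibly on $H^0(A,\cL)$ (see \cite[Section 6.4]{bl}).

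It follows that $\nu(z)$ is the least order of vanishing along $\{z\}\times Q$ of the pull-back of the theta divisor to $A\times Q$. By the singularity theorem this order is $h^0_Q(\kappa\otimes j(z))$.
\end{proof}

\subsection{Comparing two Jacobians}

Now let $i:A\hookrightarrow JD$ be an abelian subvariety with complement $Q$, so that $\widehat A=JD/Q$, and let $j:A\lra JX$ be any polarized homomorphism. Composing an Abel map of $X$ with $\hat\jmath$ we get a map
\[
a:X\lra\widehat A=JD/Q,
\]
whose image generates $\widehat A$. The next proposition says that points of $X$ act on line bundles on $D$ in the way that points of $D$ do.

\begin{prop}\label{compare}
Let $L$ be a line bundle on $D$ and let $t,t'\in X$.
\begin{enumerate}
\item[a)] If $\beta\in JD$ lifts $a(t)-a(t')$, then $h^0_Q(L\otimes\beta)\ge h^0_Q(L)-1$.
\item[b)] If $h^0(L)=h^0_Q(L)$ and $v\in H^1(\cO_D)$ lifts a vector of $da(T_tX)$, then $\cup\, v:H^0(L)\lra H^1(L)$ has rank at most one.
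\end{enumerate}
\end{prop}

\begin{proof}
Put $Q'=\Ker\hat\jmath$. Let $\kappa$ and $\kappa'$ be given by Lemma \ref{span} for $i$ and for $j$, with the same $\cL$.

a) Suppose first that $\chi(L)=0$. After a twist by $Q$ we may write $L=\kappa\otimes i(z)$. Choose $w\in A$ with $\lambda(w)=a(t)-a(t')$. Then $i(w)\equiv\beta$ modulo $Q$ and $j(w)\equiv\cO_X(t-t')$ modulo $Q'$. Therefore
\begin{align*}
h^0_Q(L\otimes\beta)=\nu(z+w)&=h^0_{Q'}\bigl(\kappa'\otimes j(z)\otimes\cO_X(t-t')\bigr)\\
&\ge\nu(z)-1=h^0_Q(L)-1 .
\end{align*}
In general let $E$ be a general effective divisor of degree $|\chi(L)|$. If $\chi(L)<0$, adding $E$ changes neither $h^0_Q(L)$ nor $h^0_Q(L\otimes\beta)$. If $\chi(L)>0$, subtracting $E$ lowers both by $\deg E$. This reduces us to the first case.

b) Suppose that the rank is at least two. We regard $\cup\, v$ as the bilinear form $(s,\sigma)\mapsto\langle v,s\sigma\rangle$ on $H^0(L)\times H^0(\omega_D\otimes L^{-1})$. Let $E_1$ and $E_2$ be general effective divisors of degrees $h^0(L)-2$ and $h^1(L)-2$. Evaluations at general points span $H^0(L)^*$. Hence, as $E_1$ varies, the Pl\"ucker vectors of the planes $H^0(L(-E_1))$ span $\bigwedge^2H^0(L)$, and similarly for $\omega_D\otimes L^{-1}$. So our form is non-degenerate on
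\[
H^0(L(-E_1))\times H^0(\omega_D\otimes L^{-1}(-E_2)).
\]
The line bundle $L_1=L(E_2-E_1)$ has $\chi(L_1)=0$ and $h^0(L_1)=h^0_Q(L_1)=2$, and the restricted form is its cup product with $v$. Thus
\begin{equation}\label{nonzero}
\det\bigl(\cup\, v:H^0(L_1)\lra H^1(L_1)\bigr)\ne0 .
\end{equation}

Write $L_1=\kappa\otimes\alpha\otimes i(z)$ with $\alpha\in Q$, so that $\nu(z)=2$, and choose $u\in T_0A$ with $di(u)\equiv v$ modulo $T_0Q$. Modulo $T_0Q'$, the vector $dj(u)$ is a vector $v'$ tangent to the Abel curve of $X$ at $t$. Cup product with $v'$ factors through evaluation at $t$, so it has rank at most one on every line bundle on $X$. By \eqref{kempf}, the quadratic term of the equation of $\Theta_X$ at any singular point vanishes on $v'$.

Since $\nu(z)=2$, the pull-backs of the two theta divisors are singular along $\{z\}\times Q$ and $\{z\}\times Q'$. At these points their quadratic terms therefore involve only the coordinates of $A$. So for each of the sections of $\cL$ coming from $X$, the quadratic term at $z$ vanishes on $u$. By Lemma \ref{span} the same holds for every section of $\cL$, and in particular for the section $\theta_\alpha$ coming from $D$. By \eqref{kempf} this contradicts \eqref{nonzero}.
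\end{proof}

\section{Global Torelli: Prym varieties of wide coverings}

Let $\pi:D\lra C$ be a covering of degree $d\ge2$. Put $g=g(C)$ and write $\pi_*\cO_D=\cO_C\oplus\cE$, where $\cE$ is the kernel of the trace. We say that $\pi$ is \emph{wide} if
\[
H^0(C,\cE\otimes M)=0\qquad\text{for general } M\in\Pic^{g+3}(C).
\]
The same vanishing then holds for general $M$ of smaller degree. A double covering is wide exactly when it has at least $8$ branch points. For a wide covering $\pi^*:JC\lra JD$ is injective, because a non-trivial element of its kernel would give a subsheaf of $\cE$ of rank one and degree $0$.

\begin{thm}\label{wide}
Let $\pi$ be wide and let $j:P(\pi)\lra JX$ be a polarized homomorphism. Then there is an isomorphism $\psi:X\lra D$ such that $j=\pm\psi^*|_{P(\pi)}$.
\end{thm}

The proof takes up this section. We apply Section 2 to $A=P(\pi)$ and $Q=\pi^*JC$, so that $T_0\widehat A=H^1(\cE)$. For $t\in X$ let $v_t\in H^1(\cE)$ be a generator of $da(T_tX)$. The vectors $v_t$ span $H^1(\cE)$.

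\subsection{A map from $X$ to $C$}

We say that an effective divisor $F$ on $C$ \emph{kills} $v\in H^1(\cE)$ if $v$ maps to zero in $H^1(\cE(F))$. Let $V_y\subset H^1(\cE)$ be the image of $\cE(y)|_y$ under the coboundary map. A reduced divisor $F$ kills $v$ if and only if $v\in\sum_{y\in F}V_y$. If $H^0(\cE(F))=0$, this sum is direct and its terms have dimension $d-1$. Any two points can be completed to a divisor of degree $g+3$ whose class is general. Hence $\dim V_y=d-1$ for all $y$, and $V_y\cap V_{y'}=0$ for $y\ne y'$.

\begin{lem}\label{rankone}
Let $t\in X$ be general and let $M\in\Pic^{g+k}(C)$ be general, with $k=1$ or $2$. Then $H^0(\pi^*M)=H^0(M)$ has dimension $k+1$, and $\cup\, v_t$ has rank exactly one on it.
\end{lem}

\begin{proof}
The first assertion holds because $\pi$ is wide, and the rank is at most one by Proposition \ref{compare} b). Fix an effective divisor $F$ of degree $g+k$ with $H^0(\cE(F))=0$. Wideness gives $\chi(\cE(F))<0$, so the surjection $H^1(\cE)\lra H^1(\cE(F))$ is not zero. Thus $F$ does not kill $v_t$ for general $t$, and neither do the divisors near $F$.
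\end{proof}

\begin{lem}\label{point}
There is a non-constant map $h:X\lra C$ such that $v_t\in V_{h(t)}$ for all $t$.
\end{lem}

\begin{proof}
Fix a general $t$ and put $v=v_t$. By Lemma \ref{rankone}, the divisors which kill $v$ form a hyperplane $\Lambda_M$ in $|M|\cong\PP^k$, for general $M$ of degree $g+k$ and $k=1,2$. Let $S_k\subset C^{(g+k)}$ be the closure of the union of these hyperplanes. It is an irreducible hypersurface. If $G$ kills $v$ then so does $G+x$, so by dimension
\[
S_2=S_1+C .
\]

We claim that for general $M$ of degree $g+2$ the pencil $\Lambda_M$ has a base point. Otherwise the pairs $(F,x)$ with $F\in\Lambda_M$ and $x\in F$ are parametrized by $(M,x)$, and so form an irreducible variety of dimension $g+1$. Its closure contains $\{(G+x,x)\mid G\in S_1,\ x\in C\}$, which has the same dimension, so the two coincide. Hence $F-x\in S_1$ for every point $x$ of a general $F\in S_2$. By continuity this holds for every $F\in S_2$. Since $S_2=S_1+C$, we can then replace any point of a divisor in $S_1$ by any other point without leaving $S_1$. This gives $S_1=C^{(g+1)}$, which is absurd.

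Let $B_M\ne 0$ be the base divisor of $\Lambda_M$. It depends rationally on $M$. Take $G\in S_1$ and $x\in C$ general and put $M=\cO_C(G+x)$. Then $(M,x)$ is a general pair, so $x\notin B_M$. As $G+x\in\Lambda_M$, we get $B_M\le G$. So $B_M$ does not change when $x$ moves and $G$ stays fixed. In other words, the differential of $M\mapsto B_M$ vanishes on the tangent direction to the Abel curve at $x$. These directions span $H^1(\cO_C)$, so $B_M$ is independent of $M$.

Let $y$ be a point of this divisor. For general $M$ the system $|M(-y)|$ is a pencil, hence $\Lambda_M=y+|M(-y)|$. Thus $y+F$ kills $v$ for general $F\in C^{(g+1)}$. Take general points $z_1,\dots,z_{g+2}$. The class of $y+\sum z_i$ is general of degree $g+3$, so the sum $V_y+\sum V_{z_i}$ is direct. For each $i$, the vector $v$ lies in the subsum which omits $V_{z_i}$. Therefore $v\in V_y$.

The point $y$ is unique and the condition $v_t\in V_y$ is closed in $X\times C$, so we obtain a morphism $h$. It is not constant, because the $v_t$ span $H^1(\cE)$.
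\end{proof}

\subsection{Integrality}

Let $U\subset C$ be the complement of the branch points of $\pi$ and $h$. For $t$ in a small disc of $h^{-1}(U)$, let $x_1(t),\dots,x_d(t)$ be the points of $D$ over $h(t)$. We use a local coordinate of $C$ as a coordinate on $X$ and $D$, and we denote derivatives by a dot. The derivative $\dot x_i\in H^1(\cO_D)$ of $\cO_D(x_i(t))$ is the coboundary of the simple pole with coefficient $1$ at $x_i(t)$. The images of the $\dot x_i$ span $V_{h(t)}$, and the only relation among them comes from $\sum\dot x_i\in H^1(\cO_C)$. By Lemma \ref{point},
\begin{equation}\label{coeff}
\dot a(t)\equiv\sum_{i=1}^dc_i(t)\,\dot x_i(t)\pmod{H^1(\cO_C)}
\end{equation}
for a unique holomorphic function $c$ with values in $\CC^d/\CC(1,\dots,1)$.

\begin{lem}\label{integral}
The function $c$ is locally constant and non-zero, and it is represented by a vector of $\ZZ^d$.
\end{lem}

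\begin{proof}
Since $h^{-1}(U)$ is connected and $a$ is not constant, it suffices to prove integrality on some open set. Fix a general $t_0$, and near $t_0$ lift $a(t)-a(t_0)$ to $\beta_t\in JD$ with $\beta_{t_0}=\cO_D$. For $t\ne t_0$ close to $t_0$ we have
\begin{equation}\label{drop}
h^0_Q(\beta_t\otimes\pi^*M)=k\qquad\text{if }\deg M=g+k,\ k=1,2 .
\end{equation}
Indeed, the inequality $\ge$ is Proposition \ref{compare} a). The inequality $\le$ holds because, by Lemma \ref{rankone}, not all the $k+1$ sections of a general $\pi^*M$ deform in the direction $v_{t_0}$.

For $\deg M=g+1$ put $L=L_{t,M}=\beta_t\otimes\pi^*M$ and $\Phi=\sum x_i(t)$. By \eqref{drop} there is a non-empty open set of pairs $(t,M)$ on which
\[
h^0(L)=1,\qquad h^0(L(\Phi))=2 .
\]
On this set the divisor $E$ of a non-zero section $s$ of $L$ varies holomorphically. After shrinking the set we can write
\[
E=\sum_i m_i\,x_i(t)+R_{t,M},
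\]
where the integers $m_i\ge0$ are constant and $R_{t,M}$ is disjoint from $\Phi$.

Let $(c_i)$ be any representative of $c(t)$. By \eqref{coeff} we can move $M$ together with $t$ so that $\dot L=\sum c_i\dot x_i$. The section $s$ deforms with $L$, so $(\sum c_i\dot x_i)\cup s=0$. This says that the vector $(c_i\,s(x_i))_i$ lies in the kernel of the coboundary map
\[
H^0(L(\Phi)|_\Phi)\lra H^1(L).
\]
That kernel has dimension $h^0(L(\Phi))-h^0(L)=1$. Comparing the representatives $(c_i)$ and $(c_i+1)$, we see that it also contains $(s(x_i))_i$. Hence $c_i$ takes the same value for all $i$ with $s(x_i)\ne0$. We may therefore choose the representative so that $c_i=0$ whenever $m_i=0$.

Now move $(t,M)$ with $\dot L=\sum c_i\dot x_i$ for this representative. Differentiating $L=\cO_D(E)$ gives
\[
\sum_i(c_i-m_i)\,\dot x_i=\dot R\qquad\text{in } H^1(\cO_D).
\]
The two sides are the coboundaries of sections of $\cO_D(E)|_E$ with disjoint supports. Since $h^0(L)=1$, the coboundary map $H^0(\cO_D(E)|_E)\lra H^1(\cO_D)$ is injective. Thus $c_i=m_i$ for all $i$.
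\end{proof}

\subsection{Proof of Theorem \ref{wide}}

Let $\bS$ be the local system on $U$ whose fiber at $y$ consists of the real functions on $\pi^{-1}(y)$ with sum zero, with the standard inner product. By Lemma \ref{integral}, each $t\in h^{-1}(y)$ gives a non-zero vector $c(t)\in\bS_y$, which is the orthogonal projection of an integral vector $(m_i)$. We have
\begin{equation}\label{norm}
|c(t)|^2=\frac1d\sum_{i<k}(m_i-m_k)^2\ge\frac{d-1}{d}.
\end{equation}
Equality holds exactly when $\pm c(t)$ is the projection $\epsilon_x$ of the characteristic function of a point $x\in\pi^{-1}(y)$.

The holomorphic $1$-forms on $\widehat A$ are the forms $\omega$ on $D$ with trace zero. We view them as forms on $U$ with values in $\bS\otimes\CC$, and then \eqref{coeff} reads
\[
a^*\omega=\langle c,\omega\rangle .
\]
The Hodge inner product on the $1$-forms of a curve is the one defined by the theta polarization. Both $i$ and $j$ are polarized, so they induce the same inner product on the $1$-forms of $\widehat A$:
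\[
\int_Xa^*\omega\wedge\overline{a^*\omega'}=\int_D\omega\wedge\overline{\omega'} .
\]
Hence the flat endomorphism $T$ of $\bS$ given by
\[
T_y(u)=\sum_{t\in h^{-1}(y)}\langle c(t),u\rangle\,c(t)-u
\]
satisfies $\int_DT\omega\wedge\overline{\omega'}=0$ for all $\omega,\omega'$ of trace zero. The form $T\omega$ is holomorphic and square integrable on $\pi^{-1}(U)$, so it extends to a form of trace zero on $D$. Taking $\omega'=T\omega$ we get $T\omega=0$. The values of the forms $\omega$ span $\bS_y\otimes\CC$, this being the dual of the equality $\dim V_y=d-1$. Therefore $T=0$.

Taking traces gives $\sum_t|c(t)|^2=d-1$, so $\deg h\le d$ by \eqref{norm}. On the other hand, $T=0$ shows that the vectors $c(t)$ span the $(d-1)$-dimensional space $\bS_y$. Their sum is a flat section of $\bS$, which vanishes because $D$ is connected. So $\deg h\ge d$. We conclude that $\deg h=d$ and that $c(t)=\pm\epsilon_{\psi(t)}$ for a point $\psi(t)\in D$ over $h(t)$.

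If $d\ge3$, the sign and the point are uniquely determined, and the sign is constant because $h^{-1}(U)$ is connected. If $d=2$ we can always take the sign $+$, and then the point is determined. In both cases $\psi$ extends to a morphism $X\lra D$ over $C$, and $\deg\psi=1$. The equality $a^*\omega=\pm\psi^*\omega$ says that $\hat\jmath=\pm\hat\imath\circ\psi_*$. Dualizing gives the theorem. \qed

\section{Global Torelli: arbitrary abelian subvarieties}

In view of Theorem \ref{wide}, it is enough to show that $A$ contains the Prym variety of a wide covering. The following lemma produces such coverings.

\begin{lem}\label{tower}
Let $\pi:D\lra C$ have degree $d$, with $g(D)\ge d^2(g(C)+3)$. Then $\pi$ factors as $D\stackrel{\rho}{\lra}Z\stackrel{f}{\lra}C$, where $\rho$ is wide and
\begin{equation}\label{bounded}
g(Z)+3\le(\deg f)^2(g(C)+3).
\end{equation}
\end{lem}

\begin{proof}
The inequality \eqref{bounded} holds for $Z=C$ and fails for $Z=D$. Choose a factorization satisfying it with $\deg f$ maximal, so that $\deg\rho\ge2$. Suppose that $\rho$ is not wide. Then there are an effective divisor $F$ of degree $g(Z)+3$ on $Z$ and a function $u\in H^0(D,\cO_D(\rho^*F))$ which is not in $\CC(Z)$. Let $Z'$ be the curve with function field $\CC(Z)(u)$, and let $k\ge2$ be its degree over $Z$. The function $u$ maps $Z'$ birationally onto a spectral curve of degree $k$ in the total space of $\cO_Z(F)$. That curve has arithmetic genus $k(g(Z)-1)+1+\binom k2\deg F$ (see \cite[Section 3]{bnr}). Hence
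\[
g(Z')+3\le\binom{k+1}{2}(g(Z)+3)\le k^2(g(Z)+3).
\]
So $Z'$ also satisfies \eqref{bounded}, contradicting the choice of $Z$.
\end{proof}

Since $P(\rho)\subset P(\pi)$, Lemma \ref{tower} and Theorem \ref{wide} prove part a) of Theorem \ref{main_prym}.

\begin{proof}[Proof of Theorem \ref{main}]
If $p=0$, then $j$ makes $JD$ a principally polarized direct factor of $JX$. Jacobians are indecomposable, so $j$ is an isomorphism and Torelli's theorem applies. Assume from now on that $p\ge1$.

Let $Q$ be the complement of $A$ and put $B=JD/A=\widehat Q$. Let $C$ be the normalization of the image of $D$ in $B$, and let $d$ be the degree of $\pi:D\lra C$. The projection $JD\lra B$ factors through $\Nm_\pi$, so $P(\pi)\subset A$. By Theorem \ref{main_prym} a) it suffices to show that
\begin{equation}\label{goal}
d^2(g(C)+3)\le5pe^2 .
\end{equation}
We do this with Castelnuovo's bound, as Debarre does in \cite{de}.

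The polarizations of $A$ and $Q$ have the same kernel $A\cap Q$, which is killed by $e$. So $e\lambda_Q^{-1}$ defines a polarization on $B$, which we represent by an effective divisor $H$. The Hermitian form of the pull-back of $H$ to $JD$ vanishes on $T_0A$, and on $T_0Q$ it is $e$ times that of $\Theta_D$. By Poincar\'e's formula $H$ has degree $pe$ on $D$, and so degree $\delta=pe/d$ on $C$.

For general $b\in B$ the translate $H_b$ cuts out a divisor $E_b$ of degree $\delta$ on $C$. Since $C$ generates $B$, the class of $E_b$ determines $b$ up to finitely many choices. This has two consequences. First, $\delta\ge p$, that is, $d\le e$. Second, the divisors $E_b+E_{b'}+E_{-b-b'}$ form a family of dimension $2p$ in the linear series cut out by $|3H|$. As $3H$ is very ample, $C$ is birational to a non-degenerate curve of degree $3\delta$ in some $\PP^s$ with $s\ge2p$. Castelnuovo's bound \cite[Chapter III]{acgh} gives
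\[
g(C)\le\frac{(3\delta-1)^2}{2(s-1)}\le\frac{9p^2e^2}{(4p-2)d^2}.
\]
If $p\ge2$ we obtain $d^2(g(C)+3)\le3pe^2+3e^2\le5pe^2$. If $p=1$, then $g(C)=1$ and $d^2(g(C)+3)\le4e^2$. This proves \eqref{goal}.
\end{proof}

To deduce Corollary \ref{intrinsic} we bound the codimension in terms of the degree. The argument uses traces of holomorphic forms, in the manner of Alzati and Pirola \cite{ap}.

\begin{lem}\label{degree}
If $A\subset JD$ has dimension $q$, codimension $p$ and degree $\chi$, then $\min(p,q)<\chi$.
\end{lem}

\begin{proof}
We may assume that $p,q\ge1$. By Poincar\'e's formula the map $D^{(p)}\lra JD/A$ is generically finite of degree $\chi$. Write $T_0JD=T_0Q\oplus T_0A$. At the $\chi$ points of a general fiber, the tangent spaces to $D^{(p)}$ are the graphs of linear maps $M_1,\dots,M_\chi:T_0Q\lra T_0A$. Each of these spaces is spanned by $p$ general points of the canonical curve, so each $M_k$ has rank $\min(p,q)$.

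For a linear map $N:T_0A\lra T_0Q$, let $\Omega_N$ be the invariant $p$-form on $JD$ obtained by pulling back a fixed volume form of $T_0Q$ under $(u,w)\mapsto u+Nw$. The trace of $\Omega_N$ from $D^{(p)}$ to $JD/A$ is holomorphic, so it is a constant multiple of $\Omega_0$. The constant is $\sum_k\det(1+NM_k)$. It does not depend on $N$, because
\[
\int_{D^{(p)}}\Omega_N\wedge\overline{\Omega_0}=\int_{JD}\frac{\Theta_D^q}{q!}\wedge\Omega_N\wedge\overline{\Omega_0}
\]
does not, $T_0Q$ and $T_0A$ being orthogonal. Thus $\sum_k\det(1+NM_k)=\chi$ for all $N$.

If $\min(p,q)\ge\chi$, we can choose vectors $u_k$ such that the $M_ku_k$ are linearly independent, and then $N$ such that $NM_ku_k=-u_k$ for all $k$. All the determinants vanish for this $N$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intrinsic}]
Suppose that $A\subset JD$ and $\dim A\ge5\chi^3$. Lemma \ref{degree} gives $p<\chi$, and clearly $e\le\chi$. So $g(D)\ge5pe^2$ and Theorem \ref{main} applies.
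\end{proof}

\section{The fibers of the Prym map for large ramification}

Theorem \ref{wide} identifies a polarized isomorphism on the Prym variety of the top step of a tower. The next lemma describes the freedom that remains.

\begin{lem}\label{glue}
Let $\rho:D\lra Z$ be a covering of degree $m$ with $\rho^*$ injective, and let $f:Z\lra C$ and $f':Z\lra C'$ be coverings. The following are equivalent:
\begin{enumerate}
\item[a)] There is a polarized isomorphism $P(f\rho)\lra P(f'\rho)$ which is the identity on $P(\rho)$.
\item[b)] There is a polarized isomorphism $P(f)\lra P(f')$ which fixes every point of $P(f)[m]$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\rho^*$ is injective, $\Ker\Nm_\rho$ is connected and equals $P(\rho)$. As $\Nm_\rho\circ\rho^*=m$, the isogeny
\[
P(\rho)\times P(f)\lra P(f\rho),\qquad(u,w)\longmapsto u+\rho^*w
\]
has kernel $\{(-\rho^*w,w)\mid w\in P(f)[m]\}$. It pulls the polarization back to the product of that of $P(\rho)$ and $m$ times that of $P(f)$. The same holds for $f'$. If $\varphi$ is as in b), then $\mathrm{id}\times\varphi$ matches the two kernels and descends to an isomorphism as in a). Conversely, an isomorphism as in a) takes the complement $\rho^*P(f)$ of $P(\rho)$ to $\rho^*P(f')$, and it is the identity on $P(\rho)\cap\rho^*P(f)=\rho^*P(f)[m]$.
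\end{proof}

\begin{proof}[Proof of Theorem \ref{main_prym} b)]
Take the factorization of Lemma \ref{tower}. By Lemma \ref{glue}, the coverings $f'\rho$ in the statement have the same polarized Prym variety as $\pi$.

Conversely, let $\pi':D'\lra C'$ be a covering with a polarized isomorphism $P(\pi)\lra P(\pi')$. We apply Theorem \ref{wide} to its restriction to $P(\rho)$. After identifying $D'$ with $D$, and changing the sign if necessary, the isomorphism is the identity on $P(\rho)$. In particular $\Nm_{\pi'}$ vanishes on $P(\rho)=\Ker\Nm_\rho$. The Abel map of $C'$ is injective, so $\pi'$ is constant on the fibers of $\rho$. Hence $\pi'=f'\rho$ for some $f'$, and Lemma \ref{glue} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_failure}]
Let $Z$ be the curve $y^2=x^5+x$, of genus $2$, with hyperelliptic involution $\iota$. The involutions $\tau(x,y)=(1/x,y/x^3)$ and $\iota\tau$ are conjugate under $(x,y)\mapsto(-x,\sqrt{-1}\,y)$. So they define two double coverings $f_1,f_2:Z\lra E$ of the same elliptic curve. The maps $f_1^*$ and $f_2^*$ are injective, and $\tau$ acts on their images by $1$ and $-1$ respectively. Hence these images are orthogonal and meet only in points of order dividing $2$. Put
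\[
\eta_\pm=f_1^*\pm2f_2^*:E\lra JZ .
\]
If $\eta_\pm(u)=0$, then $f_1^*u$ lies in both images, so $2u=0$ and then $u=0$. Thus $E_\pm=\eta_\pm(E)$ are two distinct elliptic curves in $JZ$, and $\Theta_Z\cdot E_\pm=2+4\cdot2=10$. The maps
\[
f_\pm:Z\lra JZ/E_\pm
\]
have degree $10$ and satisfy $\Ker\Nm_{f_\pm}=E_\pm$. Since $\eta_+$ and $\eta_-$ agree on $E[2]$, the polarized isomorphism $\eta_-\circ\eta_+^{-1}:P(f_+)\lra P(f_-)$ fixes every point of $P(f_+)[2]$.

Let $\rho:D\lra Z$ be a double covering branched at $r-4\ge14$ general points, and put $\pi_\pm=f_\pm\circ\rho$. These coverings have degree $20$ and ramification degree $2g(D)-2=r$. They do not factor through a non-trivial isogeny, because $\pi_\pm^*=\rho^*f_\pm^*$ is injective. By Lemma \ref{glue} their polarized Prym varieties are isomorphic.

Finally, $g(D)\ge10$. By the Castelnuovo-Severi inequality, the involution of $\rho$ is the only involution of $D$ with quotient of genus $2$. So every automorphism of $D$ descends to an automorphism of $Z$ preserving the branch divisor, which must be the identity because the divisor is general. It follows that every automorphism of $D$ preserves the subvariety $P(\pi_+)=P(\rho)+\rho^*E_+$ of $JD$. This subvariety is different from $P(\pi_-)$, so $\pi_+$ and $\pi_-$ are not isomorphic.
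\end{proof}

\end{document}
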